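\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\diam}{diam}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\ZZ{\mathbb{Z}}
\def\GG{\mathbb{G}}
\def\R{\mathcal{R}}
\def\L{\mathcal{L}}
\def\P{\mathcal{P}}
\def\S{\mathcal{S}}
\def\W{\mathcal{W}}

\title{Gumbel fluctuations of the maximal flow\\ in first passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract:}
We study the maximal flow between the bottom and the top of a straight cylinder of side $n$ and height $h$ in i.i.d.\ first passage percolation on $\ZZ^d$, $d\geq4$. The capacities are non-constant, take values in $[0,1]$, and have mean at least $\mu_d$, where $\mu_d<1$ and $\mu_d=O((\log d)^3/d)$. This covers every bounded non-constant law when $d$ is large, and Bernoulli percolation down to a factor $O((\log d)^3)$ from the critical point. For a wide range of heights, including the cube, we prove that the flow has Gumbel fluctuations, with variance asymptotic to $\pi^2\sigma^2n^{d-1}/(12\log h)$. The superconcentration bound of Dembin and Garban is therefore sharp. We also prove a central limit theorem, with variance $\sigma^2n^{d-1}$, for the flow between the two halves of the boundary.

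\medskip
\noindent{\it AMS 2010 subject classifications:} primary 60K35, secondary 60G70, 82B44.

\noindent{\it Keywords:} First passage percolation, maximal flow, minimal cutset, Gumbel law, superconcentration.

\section{Introduction}

Give the edges of $\ZZ^d$ independent random capacities, and ask how much fluid can cross a large cube per unit of time. Kesten \cite{K87} studied this problem in 1987 as a higher dimensional form of first passage percolation: the maximal flow is the least weight of a surface, as a passage time is the least weight of a path. The first order is now well understood. The flow per unit area converges to the flow constant \cite{K87,Z18,RT10}. Rossignol and Th\'eret \cite{RT18} showed that this constant exists without moment assumptions and is continuous in the law of the capacities.

Much less is known about the fluctuations. For a cylinder whose dimensions are all of order $n$, and for two-valued capacities, Dembin and Garban \cite{DG} placed the variance between $cn^{d-2}$ and $Cn^{d-1}/\log n$. To our knowledge, neither the order of the variance nor a limit law was known in any dimension $d\geq3$.

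Our first result, Theorem~\ref{t:gumbel}, gives both for $d\geq4$, under a lower bound on the mean capacity which becomes very weak in high dimension. The flow behaves like the minimum of $h$ Gaussian variables, one for each height at which a cutset may sit. Its limit law is thus the Gumbel law, and the logarithm in the bound of Dembin and Garban cannot be improved. Our second result, Theorem~\ref{t:clt}, shows that the logarithm disappears and the fluctuations are Gaussian when the boundary of the cutset is fixed.

Section~\ref{s:def} contains the definitions, the earlier work, the statements and the plan of the proof. Section~\ref{s:walls} describes a cutset in terms of walls. The main estimate, which says that the walls of a minimal cutset are sparse, is proved in Section~\ref{s:sparse}. In Section~\ref{s:local} we use it to express the flows through sums of local terms, and in Section~\ref{s:limit} we derive the limit laws.

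\section{Definitions, background and main results}\label{s:def}

\subsection{Definition of the maximal flows}

Let $(t(e))$ be i.i.d.\ capacities with law $G$ on the edges of $\ZZ^d$, and put $T(E)=\sum_{e\in E}t(e)$. Consider a finite subgraph with disjoint sets of sources and sinks. By the max-flow min-cut theorem, the maximal flow from the sources to the sinks is the minimum of $T(\partial A)$, where $A$ contains all sources and no sink, and $\partial A$ is the set of edges of the subgraph with exactly one end in $A$. We only use this description.

Write $D=d-1$ and $\Lambda_n=\{1,\dots,n\}^D$. Let $\partial\Lambda_n$ be the union of the faces of $\Lambda_n$. We consider two flows.
\begin{itemize}
\item $\phi(n,h)$ is the maximal flow in $\Lambda_n\times\{0,\dots,h\}$ from the bottom layer to the top layer.
\item $\tau(n,h)$ is the maximal flow in $\Lambda_n\times\{-h,\dots,h+1\}$ from the boundary vertices of height at most $0$ to those of height at least $1$. The boundary consists of the bottom, the top and the vertices above $\partial\Lambda_n$.
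\end{itemize}
For Bernoulli capacities, $\phi(n,h)$ is the maximal number of edge-disjoint open paths crossing the cylinder.

\subsection{Background on maximal flows}

Let $p_c(d)$ be the critical parameter of bond percolation. It satisfies $p_c(d)\leq1/2$ and $p_c(d)\sim1/(2d)$ \cite{K90}.

\begin{thm}[\cite{K87,Z00,RT10}]\label{t:old}
Let $G$ have bounded support. There is a constant $\nu_G$ such that $\tau(n,h)/n^{d-1}\to\nu_G$ in $L^1$ as $n\to\infty$, whenever $h=h(n)\to\infty$. The same holds for $\phi(n,h)$ if in addition $h=o(n)$. Moreover $\nu_G>0$ if and only if $G(\{0\})<1-p_c(d)$.
\end{thm}

The following is the analogue for surfaces of the bound of Benjamini, Kalai and Schramm \cite{BKS} on passage times.

\begin{thm}[\cite{DG}]\label{t:DG}
Let $G$ be supported on two values $0<a<b$. There are $C,h_0$ such that $\Var\phi(n,h)\leq Cn^{d-1}/\log n$ for $h\geq h_0n$. If $G(\{b\})>p_c(d)$, then $\Var\phi(n,h)\geq cn^{d-1}/h$ for some $c>0$.
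\end{thm}

\subsection{Main results}

Let $\eta\in(0,1/2)$ and $C_*$ be the absolute constants chosen in Lemma~\ref{l:first}. Throughout the paper we assume that
\begin{equation}\label{H}\tag{H}
\begin{gathered}
d\geq4,\quad G\text{ is a law on $[0,1]$ which is not a Dirac mass, and}\\
\mu:=\EE[t(e)]\ \geq\ \mu_d:=\min\Big(1-\eta,\ C_*\frac{(\log d)^3}{d}\Big).
\end{gathered}
\end{equation}
We take $C_*$ large enough that $\mu_d>p_c(d)$ and $\mu_d\geq1/D$. We call $h=h(n)$ \emph{moderate} if $(\log n)^{10}\leq h\leq\exp(n^\kappa)$, where $\kappa=\kappa(d)>0$ is a small constant. Set
\[
a_h=\sqrt{2\log h},\qquad b_h=a_h-\frac{\log\log h+\log4\pi}{2a_h}.
\]

\begin{thm}\label{t:gumbel}
Assume \eqref{H}. There are $\sigma>0$ and a polynomial $P$ of degree $d-1$ with leading coefficient $\nu_G$, both depending only on $d$ and $G$, such that for every moderate $h$ and every $y\in\mathbb R$,
\[
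\lim_{n\to\infty}\PP\Big[\phi(n,h)\geq P(n)-\sigma n^{(d-1)/2}\Big(b_h+\frac{y}{a_h}\Big)\Big]=\exp(-e^{-y}).
\]
The first two moments of the rescaled flow converge as well. In particular,
\[
\Var\phi(n,h)\ \sim\ \frac{\pi^2\sigma^2}{12}\,\frac{n^{d-1}}{\log h}.
\]
\end{thm}

\begin{thm}\label{t:clt}
Assume \eqref{H}. There is a polynomial $P'$ of degree $d-1$ with leading coefficient $\nu_G$ such that, for every moderate $h$ and with the same $\sigma$,
\[
\frac{\tau(n,h)-P'(n)}{\sigma n^{(d-1)/2}}\longrightarrow\mathcal N(0,1)\ \text{ in law},\qquad\Var\tau(n,h)\sim\sigma^2n^{d-1}.
\]
\end{thm}

\begin{rem}
After rescaling, every bounded non-constant law satisfies \eqref{H} for all large $d$. The upper bound of Theorem~\ref{t:DG} is therefore sharp, at $h=\lceil h_0n\rceil$, for each two-valued law in high dimension, and in every dimension $d\geq4$ when $a/b\geq1-\eta$. Our results do not cover $d=3$, tilted cylinders, unbounded capacities, or Bernoulli parameters between $p_c(d)$ and $\mu_d$.
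\end{rem}

\subsection{About the rigidity of minimal cutsets}

The minimal cutset for $\tau$ is the zero temperature interface of the Ising ferromagnet with couplings $t(e)$. It was predicted to be rough for $d\leq3$, and rigid for $d\geq4$ at weak disorder \cite{HH}. Bovier and K\"ulske \cite{BK} proved rigidity in a solid-on-solid approximation. The closest earlier work is that of Bassan, Gilboa and Peled \cite{BGP}. They prove rigidity and decay of correlations for the true interface when $d\geq4$ and $G$ is a non-atomic law on $[a,b]$ with $a>0$ and $(b-a)/a\leq c\sqrt d/\log d$. They also treat some unbounded laws.

We cannot use their theorem. The cutset for $\phi$ has a free boundary and no prescribed height, and our capacities may vanish. We prove instead a new rigidity estimate, Proposition~\ref{p:sparse}, which borrows several ideas:
\begin{itemize}
\item The decomposition into walls is Dobrushin's \cite{Dob}.
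\item Comparing the minimal energy with its value in a modified environment of the same law, uniformly over the modifications, is the method of Ding and Zhuang \cite{DZ}. It relies on the coarse graining of Fisher, Fr\"ohlich and Spencer \cite{FFS}.
\item From \cite{BGP} come the use of vertical shifts as modifications, the restriction of the minimum to surfaces with few layers, and coarse graining along a few axes only.
\item The small entropy of contours in high dimension was found by Lebowitz and Mazel \cite{LM}.
\end{itemize}

Our argument has three further features. We make the vertical direction periodic, so that all heights play the same role. We remove a group of walls chosen by a maximization, which controls the other walls nearby. Finally, we reduce the finest step of the coarse graining to a linear form in the capacities, and this is why only the mean of $G$ enters \eqref{H}.

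Once the walls are known to be sparse, we show that $\phi$ is, with high probability, essentially the minimum over heights $k$ of sums $Y_k$ of local terms. Moderate deviations and Poisson approximation then give the theorems.

\subsection{More notations, and four classical tools}

In Sections~\ref{s:walls} and~\ref{s:sparse}, $C$ and $c$ are positive absolute constants. Afterwards they may depend on $d$ and $G$. The constants $C_d,c_d$ depend only on $d$. All may change from line to line. We use the following results.
\begin{itemize}
\item[(T1)] \cite{Tal} If $f$ is a concave function of independent $[0,1]$-valued variables, and is $L$-Lipschitz for the Euclidean norm, then $\PP[|f-\mathrm{med}f|\geq\lambda]\leq4e^{-\lambda^2/(16L^2)}$.
\item[(T2)] \cite[Chapter 9]{FMN} Consider $N$ variables bounded by $A$, with a dependency graph of degree less than $\Delta$. The $r$-th cumulant of their sum is at most $2^{r-1}r^{r-2}N\Delta^{r-1}A^r$ in absolute value.
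\item[(T3)] \cite[Lemma 2.3]{SS} Let $X_n$ be centered with variance $1$, with $r$-th cumulant at most $r!/n^{r-2}$ in absolute value for all $r\geq3$. Then $\PP[X_n>x]\sim1-\Phi(x)$ as $n\to\infty$, uniformly for $0\leq x\leq n^{1/4}$. Here $\Phi$ is the standard normal distribution function.
\item[(T4)] \cite{AGG} Let $(A_k)$ be finitely many events, each independent of the family of those with index outside a set $N_k\ni k$. Then
\[
\Big|\PP\Big[\bigcap_kA_k^c\Big]-e^{-\sum_k\PP[A_k]}\Big|\leq\sum_k\sum_{j\in N_k}\PP[A_k]\PP[A_j]+\sum_k\sum_{j\in N_k\setminus\{k\}}\PP[A_k\cap A_j].
\]
\end{itemize}

\section{Surfaces and walls}\label{s:walls}

\subsection{Surfaces in a periodic cylinder}

A \emph{domain} is a triple $(\Lambda,h,Z)$. Here $\Lambda\subset\ZZ^D$ is a cube with $\ell\geq2$ vertices per side, $h\geq5$, and the \emph{pinned set} $Z$ is either empty or a connected union of faces of $\Lambda$. We work in the graph $\GG=\Lambda\times\ZZ_h$, with $\ZZ_h=\ZZ/h\ZZ$. Vertices of $\Lambda$ are called \emph{columns} and its edges \emph{bonds}.

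The \emph{vertical} edge $[x,k]$ joins $(x,k)$ to $(x,k+1)$. The \emph{lateral} edge joining $(x,k)$ to $(x+e_i,k)$ lies above the bond $\{x,x+e_i\}$. We say that both edges have height $k$ and are in column $x$. We write $e+j$ for the edge $e$ moved up by $j$. A \emph{standing square} consists of two consecutive lateral edges above a bond and the two vertical edges between them. A \emph{lying square} consists of four lateral edges of equal height above a unit square of $\Lambda$. Two edges are \emph{adjacent} if they belong to a common square.

A \emph{surface} is a set $S$ of edges which contains an even number of edges of every square and an odd number of vertical edges in every column. It is \emph{admissible} if its only vertical edge in each column $x\in Z$ is $[x,0]$. Give the edges i.i.d.\ capacities with law $G$, and independent marks uniform on $(0,1)$. The \emph{ground state} is the admissible surface of least capacity, ties being broken by the least sum of marks. It is a.s.\ unique.

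\begin{rem}\label{r:glue}
The graph $\GG$ is obtained from a cylinder by gluing its top to its bottom. If a set $A$ contains the bottom and avoids the top, then $\partial A$ is a surface with no lateral edge in the glued layer. Conversely, every such surface $S$ is of this form. Indeed, let $A$ be the set of vertices with an even number of vertical edges of $S$ below them. The standing squares show, by induction on the height, that $\partial A=S$.
\end{rem}

\subsection{Geometry of the walls}

Fix a surface $S$. A column $x$ is \emph{regular} if $S$ has exactly one vertical edge in it and no lateral edge above a bond containing $x$. The \emph{walls} are the connected components of the set of other columns. A bond \emph{of} a wall has both ends in that wall. Every lateral edge of $S$ lies above a bond of a wall. We often use two facts.
\begin{itemize}
\item[(a)] If $S$ has no lateral edge above the bond $xy$, then its vertical edges in $x$ and in $y$ have the same heights. In particular, if $x$ carries at least three vertical edges of $S$, then all its neighbours belong to its wall.
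\item[(b)] Two sides of a unit square of $\Lambda$ cannot be bonds of different walls, since their ends are equal or neighbours.
\end{itemize}
For $\Gamma\subset\Lambda$, let $S_\Gamma$ be the set of edges of $S$ in the columns of $\Gamma$. Let $m(\Gamma)=|S_\Gamma|-|\Gamma|$, and let $\reg(\Gamma)$ be the number of regular columns in $\Gamma$. Each column of a wall $W$ carries three or more vertical edges, or is an end of a bond below a lateral edge. Hence
\begin{equation}\label{e:size}
|W|\leq2m(W).
\end{equation}
Let $\overline\Gamma$ be the union of $\Gamma$ and of the walls that meet it. We call $\Gamma$ \emph{closed} if $\overline\Gamma=\Gamma$. We call $S$ \emph{reduced} if $S_\Gamma$ is connected, for the adjacency of edges, whenever $\Gamma$ is closed and connected.

\begin{lem}\label{l:reduced}
The ground state is reduced.
\end{lem}
\begin{proof}
Let $\Gamma$ be closed and connected. A component of $S_\Gamma$ meets every standing square above a bond of $\Gamma$ in an even number of edges. Summing over the $h$ squares above a bond, we see that the number of its vertical edges has the same parity in all columns of $\Gamma$. Suppose there are several components. Then one of them, or the union of two, is a nonempty set $U$ for which this parity is even.

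If a square contains an edge $e\in U$, then all its edges in $S$ belong to $S_\Gamma$. For lateral $e$ this follows from (b). For vertical $e$, the column of $e$ carries at least three vertical edges of $S$, and we use (a). Thus $U$ meets every square in an even number of edges. It has no vertical edge in the columns of $Z$. So $S\setminus U$ is an admissible surface with no larger capacity and a smaller sum of marks, a contradiction.
\end{proof}

\begin{lem}\label{l:skeleton}
Let $S$ be reduced. Every wall satisfies $m(W)\geq D/3$. If $\Gamma$ is closed and connected, there is a connected set of at most $C(\reg(\Gamma)+m(\Gamma)/D)$ vertices of $\GG$ which comes within distance $C$ of every edge of $S_\Gamma$. In particular, there is an absolute constant $C_0\geq3$ such that every wall has $\ell^1$-diameter
\[
\diam W\leq C_0\,m(W)/D.
\]
\end{lem}
\begin{proof}
We first show that every $e\in S_W$ has at least $D$ edges of $S_W$, itself included, within two steps of adjacency.

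If $e$ is lateral, it belongs to a lying square in each of $D-1$ directions. Each such square contains another edge of $S$, which is in $S_W$ by (b), and these edges are distinct. If $e$ is vertical in a column with at least three vertical edges, the same argument applies to standing squares, by (a).

In the remaining case, $e=[x,k]$ is the only vertical edge in $x$, and $S$ has a lateral edge above some bond $xy$. Consider the standing square above $xy$ that contains $e$. If it contains a lateral edge of $S$, we apply the first case to that edge. Otherwise it contains $[y,k]$. This cannot be the only vertical edge in $y$, for then the lateral edges above $xy$ would be all in $S$ or all outside $S$. So the second case applies to $[y,k]$.

By \eqref{e:size}, $D\leq|S_W|\leq3m(W)$. Now take a maximal subset of $S_\Gamma$ whose edges are at least five steps apart. It has at most $\reg(\Gamma)+3m(\Gamma)/D$ elements, and every edge of $S_\Gamma$ is within four steps of it. Since $S_\Gamma$ is connected, its elements can be joined into a connected set by paths of bounded length, one path for each element.
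\end{proof}

\subsection{Removing walls}

Let $H(x)$ be the least element of $\{0,\dots,h-1\}$ which is the height of a vertical edge of $S$ in column $x$. We view $H$ as a map to $\ZZ_h$. We say that a function \emph{jumps} across a bond if it differs at the two ends. By (a), $H$ jumps only across bonds below a lateral edge of $S$.

For a wall $W$, keep the increments of $H$ on the bonds of $W$ and replace all other increments by $0$. By (b), these increments sum to zero around each unit square. They are therefore the increments of a function $s_W:\Lambda\to\ZZ_h$, unique up to an additive constant. The function $H-\sum_Ws_W$ is constant. If $S$ is admissible, then each $s_W$ is constant on $Z$.

\begin{lem}\label{l:remove}
Let $\W$ be a family of walls, and let $s=\sum_{W\in\W}s_W$, with any additive constant. Let $\R$ be the set of edges of $S$ in the columns of these walls, other than the edges $[x,H(x)]$. Move every edge of $S\setminus\R$ down by $s(x)$, where $x$ is its column. The result $S'$ is a surface. It is admissible if $S$ is admissible and $s=0$ on $Z$.
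\end{lem}
\begin{proof}
Above a bond $xy$ of a wall in $\W$, the set $S'$ has no lateral edge. It has one vertical edge in each of $x$ and $y$, at the common height $H(x)-s(x)=H(y)-s(y)$. Above any other bond $xy$ we have $s(x)=s(y)$, and no edge of the standing squares is removed. Indeed, if $x$ is in a wall of $\W$, then $y$ is regular, so $x$ has a single vertical edge.

Next consider a unit square of $\Lambda$. If one of its sides is a bond of a wall in $\W$, then by (b) all edges of $S$ in the lying squares above it are removed. Otherwise none is removed, and $s$ is constant on the square. The conditions on columns are clear.
\end{proof}

For $f:\Lambda\to\ZZ_h$, define the shifted environment by $t^f(e)=t(e+f(x))$, where $x$ is the column of $e$. It has the same law as $t$.

\section{The walls of a ground state are sparse}\label{s:sparse}

Let
\[
\theta=\frac{D}{16C_0(\log D)^2},\qquad\text{so that}\quad c\leq\theta\leq\frac D{16C_0}.
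\]
A surface is \emph{$M$-sparse} if $m(\Gamma)\leq M+\theta\reg(\Gamma)$ for every closed connected $\Gamma$. In that case
\begin{equation}\label{e:sparse}
m(\overline\Gamma)\leq M+\theta|\Gamma|\qquad\text{for every connected }\Gamma.
\end{equation}

\begin{prop}\label{p:sparse}
Assume \eqref{H}. In every domain with $\ell\geq C_d$, and for every $M\geq0$,
\[
\PP[\text{the ground state is not $M$-sparse}]\leq(\ell h)^{C_d}\exp(-c_dM^{1/4}).
\]
\end{prop}

The idea is as follows. If a group of walls is too large, we remove it and shift the environment accordingly. This produces a much cheaper surface in a shifted environment. We then show by chaining that no shift can lower the minimal capacity by so much.

\subsection{Coarse graining}

For a power of two $r\leq\ell$, cut a side of $\Lambda$ into consecutive intervals of length $r$, merging the remainder with the last one. These partitions are nested, and their intervals have lengths in $[r,2r)$.

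Fix an order of the $D$ axes. For $j=qD+i$ with $0\leq i<D$, let $\P_j$ be the product partition which uses $r=2^{q+1}$ on the first $i$ axes and $r=2^q$ on the others. Here $0\leq j\leq j_*:=D\lfloor\log_2\ell\rfloor$, and $\P_{j_*}=\{\Lambda\}$. The blocks of $\P_j$ have volume at least $2^j$ and sides at most
\[
w_j:=4\cdot2^{j/D}\leq4\cdot2^{j/3}.
\]
For a function $f$ on $\Lambda$, let $f_j$ be equal, on each block of $\P_j$, to the most frequent value of $f$ there, with a fixed rule for ties. A block is \emph{marked} if $f_j$ takes another value on a neighbouring block. Unless $f_j$ is constant, it is determined by the marked blocks and its values on them.

\begin{lem}\label{l:coarse}
Let $J_i$ be the number of jumps of $f$ along the $i$-th axis, and $J=\sum_iJ_i$. Then
\[
|\{f\neq f_j\}|\leq w_j\sum_{i\leq\min(j,D)}J_i,\qquad\#\{\text{marked blocks}\}\leq16Dw_j2^{-j}J.
\]
\end{lem}
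\begin{proof}
Let $Q,Q'$ be equal or neighbouring blocks, and let $X,X'$ be independent and uniform in them. Replace the coordinates of $X$ by those of $X'$ one at a time, starting with the axis along which $Q$ and $Q'$ differ, if there is one. Each step moves along a line chosen uniformly among the lines of that direction which cross $Q$, or among those which cross $Q'$. The value of $f$ can change only if this line has a jump inside $Q\cup Q'$. Hence
\[
\PP[f(X)\neq f(X')]\leq\frac{w_j\,\#\{\text{jumps inside }Q\cup Q'\}}{\min(|Q|,|Q'|)}.
\]
If $Q=Q'$, the left side is at least the proportion of $Q$ on which $f\neq f_j$. Only the first $\min(j,D)$ axes carry bonds inside $Q$, and the first bound follows.

Suppose $f_j$ equals $\alpha$ on $Q$ and differs from $\alpha$ on $Q'$. Then $\PP[f(X')=\alpha]\leq1/2$, and $\PP[f(X)=\beta]\leq1/2$ for each $\beta\neq\alpha$. So $\PP[f(X)\neq f(X')]\geq1/4$. A bond lies in $Q\cup Q'$ for at most $2D$ neighbouring pairs, and the second bound follows.
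\end{proof}

\subsection{Choice of the walls to be removed}

Fix an integer $M\geq1$. We call $(S,\Gamma)$ an \emph{$M$-pair} if the following hold: $S$ is a reduced admissible surface; $\Gamma$ maximizes $m(\Gamma)-\theta\reg(\Gamma)$ among nonempty closed connected sets; this maximum is positive; and $m(\Gamma)=M$. The set of $M$-pairs is deterministic. For such a pair, $S$ is $M$-sparse and
\[
M\geq D/3,\qquad\reg(\Gamma)\leq M/\theta,\qquad|\Gamma|\leq|S_\Gamma|\leq CM.
\]
By maximality,
\begin{equation}\label{e:max}
m(\overline{\Gamma_1})\leq M+\theta|\Gamma_1\setminus\Gamma|\qquad\text{for every connected }\Gamma_1\supset\Gamma.
\end{equation}

Apply Lemma~\ref{l:remove} to the walls contained in $\Gamma$, with $s=0$ on $Z$, or at a fixed corner if $Z=\emptyset$. This defines $s$, $\R$ and $S'$. We have $|\R|=M$, and $H-s$ is constant on $\Gamma$. The function $s$ jumps only across bonds below the lateral edges of $S_\Gamma$, and there are at most $M$ such edges. Order the axes by increasing number of these edges. Lemma~\ref{l:coarse} then gives
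\begin{equation}\label{e:error}
|\{s\neq s_j\}|\leq w_j\min(1,j/D)\,M.
\end{equation}

Let $\S_M$ be the set of admissible surfaces with at most $M+(1+\theta)|B|$ edges in the columns of every connected set $B$. By \eqref{e:sparse} it contains $S$, and hence also $S'$. Put
\[
F(t)=\min_{S''\in\S_M}T(S'').
\]
Suppose that two deterministic functions $f,g$ agree outside a connected set $B$. Then
\begin{equation}\label{e:conc}
\PP\big[|F(t^f)-F(t^g)|\geq\lambda\big]\leq8\exp\Big(-\frac{c\lambda^2}{M+(1+\theta)|B|}\Big).
\end{equation}
To see this, condition on the capacities outside the columns of $B$. The variables $F(t^f)$ and $F(t^g)$ then have the same law. Each is a concave function of the remaining capacities, with squared Lipschitz constant at most $M+(1+\theta)|B|$. So (T1) applies to both, with the same median.

\subsection{The coarse steps}

\begin{lem}\label{l:chain}
There is an absolute constant $C_1$ such that $j_0:=\lceil C_1\log D\rceil$ satisfies $2^{j_0}\geq D^2$ and the following holds when $\ell\geq2^{j_0}$. Outside an event of probability at most $(\ell h)^{C_d}\exp(-c_dM^{1/4})$, every $M$-pair satisfies
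\[
F(t^{s_{j_0}})\geq F(t)-\frac M{4D}.
\]
\end{lem}
\begin{proof}
\emph{Counting the functions $s_j$.} There are $h$ constant functions. If $s_j$ is not constant, it has at most $N=\lfloor64D2^{-2j/3}M\rfloor$ marked blocks, and $N\geq1$.

Let $Q$ be marked and let $Q'$ be a neighbour with another value. Follow a path in $Q\cup Q'$ from a point where $s=s_j(Q)$ to a point where $s=s_j(Q')$, and stop just before the first jump. We reach a column $y\in\Gamma$ with $s(y)=s_j(Q)$. The edge $[y,H(y)]$ belongs to $S_\Gamma$, and its height is $s_j(Q)$ plus the constant value of $H-s$ on $\Gamma$. So $s_j$ is determined by this constant, the order of the axes, a list of $N$ vertical edges of $S_\Gamma$ with repetitions allowed, and one of $2D+1$ choices of block for each of them.

The set $S_\Gamma$ is connected and has at most $CM$ edges. Ordering the list along a walk around a spanning tree, we get successive displacements in $\ZZ^d$ of total $\ell^1$-norm at most $CM$. There are at most $2^{dN}\binom{CM+dN}{dN}$ such sequences of displacements. Since $M/N\leq2^j$, the number of functions $s_j$ arising from $M$-pairs is at most
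\begin{equation}\label{e:count}
(\ell h)^{C_d}\exp\big(CD^2(j+1)2^{-2j/3}M\big).
\end{equation}

\emph{One step.} The set $\{s_j\neq s_{j+1}\}$ is a union of blocks of $\P_j$, and by \eqref{e:error} it has at most $4w_jM$ points. If it is not empty, then $2^j\leq4w_jM$, so that $2^{2j/3}\leq16M$. Each of its blocks lies in a block of $\P_{j+1}$ on which $s$ is not constant. It can therefore be joined to $\Gamma$ by a path of length at most $2Dw_j\leq8D2^j$. Hence $s_j$ and $s_{j+1}$ agree outside a connected set of size at most $CDw_jM$. For each possible pair $(s_j,s_{j+1})$, \eqref{e:conc} gives
\[
\PP\big[|F(t^{s_j})-F(t^{s_{j+1}})|\geq2^{-j/12}M\big]\leq8\exp\big(-cD^{-2}2^{-j/2}M\big).
\]
Choose $C_1$ so large that $\sum_{j\geq j_0}2^{-j/12}\leq1/(8D)$, and that for $j\geq j_0$ the last exponent is at least four times the exponent in \eqref{e:count}. Only the indices with $2^{j/2}\leq(16M)^{3/4}$ matter. By a union bound, outside an event of the required probability, every $M$-pair satisfies
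\[
|F(t^{s_{j_0}})-F(t^{s_{j_*}})|\leq M/(8D).
\]

\emph{The last step.} The function $s_{j_*}$ is constant. If $Z=\emptyset$, then $\S_M$ is invariant under vertical translations, so $F(t^{s_{j_*}})=F(t)$. Suppose that $Z\neq\emptyset$ and $s_{j_*}\neq0$. Then $s\neq0$ on at least half of $\Lambda$, while $s=0$ on a face. At least half of the lines orthogonal to this face contain a jump, so $\ell^{D-1}\leq2M$ and $|\Lambda|\leq CM^{3/2}$. Apply \eqref{e:conc} with $B=\Lambda$ and $\lambda=M/(8D)$ to each of the $h$ constants. This bounds the probability of a larger deviation by $8h\exp(-c_dM^{1/2})$.
\end{proof}

\subsection{The fine step}

\begin{lem}\label{l:first}
There are absolute constants $\eta$ and $C_*$ such that the following holds under \eqref{H}. Outside an event of probability at most $(\ell h)^{C_d}e^{-c_dM}$, every $M$-pair satisfies
\[
F(t^{s_{j_0}})<T(S)-\mu M/2.
\]
\end{lem}
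\begin{proof}
Let $B=\{s\neq s_{j_0}\}$, and let $E$ be the set of edges of $S\setminus\R$ in the columns of $B$. Let $E'$ be obtained by moving each edge of $E$ up by $s_{j_0}(x)-s(x)$, where $x$ is its column. Computing the capacity of $S'\in\S_M$ in the environment $t^{s_{j_0}}$ gives
\[
F(t^{s_{j_0}})\leq T(S)-\L(t),\qquad\text{where }\ \L(t)=T(\R)+T(E)-T(E').
\]
For a fixed $M$-pair, $\L$ is a linear form with coefficients in $\{-1,0,1\}$ and mean $\mu M$. We bound its number of terms, and then the number of possible forms.

\emph{Size of $\L$.} Since $j_0\leq CD$, we have $w_{j_0}\leq C$, and the blocks of $\P_{j_0}$ have diameter at most $Cj_0$. By \eqref{e:error}, $|B|\leq Cj_0M/D$. Each point of $B$ lies in a block on which $s$ is not constant, so we can join it to $\Gamma$ inside this block. This adds at most $Cj_0^2M/D\leq CM/\theta$ columns to $\Gamma$. Let $\Gamma'$ be the closure of the resulting set. By \eqref{e:max},
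\[
m(\Gamma')\leq CM,\qquad\reg(\Gamma')\leq CM/\theta.
\]
In particular $|E'|=|E|\leq|B|+m(\Gamma')\leq CM$, so $\L$ has at most $CM$ terms.

\emph{Number of forms.} Use Lemma~\ref{l:remove} to remove from $S$ all walls outside $\Gamma'$. The corresponding shift is constant on $\Gamma'$, and we take it to be $0$ there. We obtain a surface $S^\circ$ which equals $S$ in the columns of $\Gamma'$ and is regular elsewhere. It has at most $CM/D$ walls. The form $\L$ is determined by $S^\circ$, by the subfamily of its walls lying in $\Gamma$, by the order of the axes and by the additive constant in $s$. It remains to count the surfaces $S^\circ$.

Order the axes now by increasing number of lateral edges of $S^\circ$. The lateral edges of $S^\circ$ at height $k$ meet each lying square evenly, so they are the jumps of a function $f^k:\Lambda\to\{0,1\}$. We record:
\begin{itemize}
\item the vertices $(x,k)$ for which $f^k(x)\neq f^k_{j_0}(x)$;
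\item for each $k$, a specified corner, at height $k$, of each block marked for $f^k_{j_0}$, together with the value of $f^k_{j_0}$ on that block;
\item the lower ends of the vertical edges of $S^\circ$ in one column of $\Gamma'$ where their number is least.
\end{itemize}
The first two items determine the lateral edges of $S^\circ$. With the third, the standing squares determine all of $S^\circ$.

By Lemma~\ref{l:coarse}, summed over $k$, and since $2^{j_0}\geq D^2$, the first two items involve at most $Cj_0M/D$ vertices. The third involves one vertex if $\Gamma'\neq\Lambda$, by (a), and at most $1+CM/|\Lambda|\leq CM/D$ vertices otherwise. All these vertices are within distance $Cj_0$ of $S_{\Gamma'}$. By Lemma~\ref{l:skeleton}, they lie in a connected subset of $\GG$ of size at most
\[
C(M/\theta+M/D)+Cj_0^2M/D\leq CM/\theta.
\]
There are at most $\ell^Dh(CD)^L$ connected sets of size $L$ with labels from a bounded alphabet. So the number of forms $\L$ is at most
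\[
(\ell h)^{C_d}e^{\varepsilon_DM},\qquad\text{where }\ \varepsilon_D=C(\log D)^3/D.
\]

\emph{Union bound.} It suffices to show that $\PP[\L\leq\mu M/2]\leq e^{-2\varepsilon_DM}$ for each form. Since $\Var t(e)\leq\mu$, Bernstein's inequality bounds this probability by $e^{-c\mu M}$. This is enough when $\mu\geq C_*(\log d)^3/d$ and $C_*$ is large.

If instead $\mu\geq1-\eta$, we use $T(E')\leq|E|$, which gives $\L\geq M-\sum_{e\in\R\cup E}(1-t(e))$. For $\lambda>0$,
\[
\PP[\L\leq M/2]\leq e^{-\lambda M/2}(1+\eta e^\lambda)^{CM}.
\]
As $\sup_D\varepsilon_D<\infty$, we conclude by taking $\lambda$ a large absolute constant and $\eta=e^{-\lambda}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:sparse}]
Suppose that the ground state $S$ is not $M_0$-sparse. By Lemma~\ref{l:reduced}, it belongs to an $M$-pair for some $M>M_0$. Also $T(S)\leq F(t)$. Since $\mu\geq1/D$, the conclusions of Lemmas~\ref{l:chain} and~\ref{l:first} cannot both hold for this pair. Summing the probabilities of the exceptional events over $M>M_0$ gives the result.
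\end{proof}

\section{The flows as sums of local terms}\label{s:local}

\subsection{Locality of sparse ground states}

Let $S$ be an $M$-sparse ground state, with $M\geq1$ and $\ell\geq C_dM$. Each wall has $m(W)\leq M$, hence $\diam W\leq C_0M/D$. Let $N(W)$ be the set of columns within $\ell^1$-distance $\diam W$ of $W$.

The complement in $\Lambda$ of the smallest box containing $W$ is connected, so we may normalize $s_W$ to vanish on it. A column outside $N(W)$ can be joined to this complement by a straight segment avoiding $W$. Thus $s_W=0$ outside $N(W)$. Let $k$ be the constant $H-\sum_Ws_W$. Then every column outside $\bigcup_WN(W)$ is regular, with its vertical edge at height $k$. We say that $S$ has \emph{level} $k$. If $Z\neq\emptyset$, each $s_W$ vanishes on $Z$, so the level is $0$.

\begin{lem}\label{l:local}
There is $C_2=C_2(d)$ such that the following holds for $M\geq1$ and $\rho=C_2M$. Let $S^1,S^2$ be $M$-sparse ground states of level $0$ in two domains whose sides and heights exceed $2\rho$. Suppose that, within sup-distance $\rho$ of a column $x$, the two cubes coincide, the two pinned sets coincide, and the capacities and marks coincide at heights in $[-\rho,\rho]$. Then $S^1$ and $S^2$ have the same edges in column $x$, and their heights lie in $(-\rho,\rho)$.
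\end{lem}
\begin{proof}
Call a column \emph{covered} if it lies in $N(W)$ for a wall $W$ of $S^1$ or of $S^2$. If $x$ is not covered, we are done. Otherwise, let $U$ be the component of $x$ among the covered columns within sup-distance $\rho/2$ of $x$.

For $y\in U$ there are distinct walls $W_1,\dots,W_q$, each taken from one of the two surfaces, such that $x\in N(W_1)$, $y\in N(W_q)$, and consecutive sets $N(W_i)$ intersect or touch. Let $\Sigma=\sum_im(W_i)$. Two points of $N(W)$ are joined by a path which meets $W$ and has at most $3\diam W+1\leq4C_0m(W)/D$ vertices. So there is a path $\Gamma$ from $x$ to $y$ which meets every $W_i$ and has $|\Gamma|\leq4C_0\Sigma/D$. For large $C_2$ it lies in both cubes. The walls of one of the two surfaces contribute at least $\Sigma/2$. Applying \eqref{e:sparse} to that surface,
\[
\Sigma/2\leq M+\theta|\Gamma|\leq M+\Sigma/4.
\]
Hence $\Sigma\leq4M$, and $U$ has diameter at most $CM$.

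For large $C_2$, it follows that $U$ is closed for both surfaces, and that its outer neighbours are regular at height $0$ for both. Join any $y\in U$ to such a neighbour by a path $\Gamma$ of length at most $CM$. The set $S^i_{\overline\Gamma}$ is connected, has at most $C_dM$ edges by \eqref{e:size} and \eqref{e:sparse}, and contains an edge of height $0$. So all edges of $S^i_U$ have heights in $(-\rho/2,\rho/2)$.

Now exchange $S^1_U$ and $S^2_U$. Standing squares above bonds inside $U$ remain even. In the standing squares above a bond leaving $U$, both surfaces have the same edges, by (a). By (b), the edges of $S^i$ in a lying square are all inside or all outside $S^i_U$. So we obtain two admissible surfaces. The exchange preserves the total capacity and the total sum of marks. By uniqueness of the ground states, $S^1_U=S^2_U$.
\end{proof}

\subsection{Local capacities}

Let $R$ be a large integer, $n\geq2R+3$ and $x\in\Lambda_n$. Let $Q_x$ be the cube with $2R+1$ vertices per side contained in $\Lambda_n$ and closest to $x+[-R,R]^D$. Let $Z_x$ be its face orthogonal to $e_1$ which is farthest from $x$, the upper one in case of a tie.

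The \emph{local ground state} at $(x,k)$ is the ground state of the domain $(Q_x,2R+1,Z_x)$, built from the capacities and marks of heights $k-R,\dots,k+R$, with $k$ playing the role of height $0$. Let $e_R(x,k)\leq d(2R+1)$ be the capacity of its edges in column $x$. Define $e'_R(x)$ in the same way with $k=0$, but with pinned set $Q_x\cap\partial\Lambda_n$ when this set is nonempty. Put
\[
Y_k=\sum_{x\in\Lambda_n}e_R(x,k),\qquad Y'=\sum_{x\in\Lambda_n}e'_R(x).
\]
For $\phi$, we glue the cylinder as in Remark~\ref{r:glue} and read heights modulo $h$. Then $(Y_k)_{k\in\ZZ_h}$ is stationary, and $Y_k$ is independent of the family of the $Y_j$ with $j$ at cyclic distance more than $2R$ from $k$.

Except when we explicitly let $R$ vary, we take $h$ moderate and
\[
R=\lceil(\log nh)^5\rceil.
\]
Then $R\leq Ch^{1/2}$. By the choice of $\kappa$, each power $R^{C_d}$ appearing below is at most $n^{1/10}$ for large $n$. We call an event \emph{negligible} if its probability is $o((nh)^{-A})$ for every $A$.

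\begin{prop}\label{p:sandwich}
Outside a negligible event,
\[
\min_{k\in\ZZ_h}Y_k\ \leq\ \phi(n,h)\ \leq\min_{R<k<h-R}Y_k\qquad\text{and}\qquad\tau(n,h)=Y'.
\]
\end{prop}
\begin{proof}
Let $M=\lfloor R/(2C_2)\rfloor$. By Proposition~\ref{p:sparse}, outside a negligible event, all local ground states are $M$-sparse, and so are the ground states of $(\Lambda_n,h,\emptyset)$ and $(\Lambda_n,2h+1,\partial\Lambda_n)$.

The ground state of $(\Lambda_n,h,\emptyset)$ has some level $k$. By Lemma~\ref{l:local}, it agrees in each column $x$ with the local ground state at $(x,k)$. Its capacity is thus $Y_k$, and this is at most $\phi(n,h)$ by Remark~\ref{r:glue}.

Conversely, fix $k$ with $R<k<h-R$. In each column $x$, take the edges of the local ground state at $(x,k)$. By Lemma~\ref{l:local}, the resulting set agrees with that local ground state in all columns within sup-distance $1$ of $x$. It is therefore a surface, of capacity $Y_k$. It avoids the glued layer, so $\phi(n,h)\leq Y_k$.

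Finally, the ground state of $(\Lambda_n,2h+1,\partial\Lambda_n)$ has level $0$. By Lemma~\ref{l:local}, it has capacity $Y'$ and avoids the glued layer. By Remark~\ref{r:glue} it is a minimal cutset for $\tau(n,h)$.
\end{proof}

\subsection{Means and covariances}

Let $R$ vary for a moment. If $R\leq R'\leq2R$, then Proposition~\ref{p:sparse} and Lemma~\ref{l:local} give
\begin{equation}\label{e:stab}
\PP[\text{the local ground states of radii $R$ and $R'$ differ in column }x]\leq Ce^{-cR^{1/4}}.
\end{equation}
This holds for both choices of pinned set, and also in the whole lattice, where $Q_x=x+[-R,R]^D$. In the whole lattice, by Borel--Cantelli, the edges in column $x$ of the local ground state at $(x,k)$ are eventually independent of $R$. As in the last proof, the limiting edges form a set $S^\infty_k$ which meets every square of $\ZZ^d$ evenly and has an odd number of vertical edges in each column. Let $e(x,k)$ be its capacity in column $x$.

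The field $e$ is stationary, and $\|e_R(x,k)-e(x,k)\|_2\leq Ce^{-cR^{1/4}}$. Since $e_R$ has range of dependence $2R$,
\begin{equation}\label{e:decay}
|\Cov(e(0,0),e(y,j))|\leq C\exp\big(-c(|y|+|j|)^{1/4}\big).
\end{equation}
Define $\gamma_j=\sum_{y\in\ZZ^D}\Cov(e(0,0),e(y,j))$ and $\sigma^2=\gamma_0$. Then $\gamma_j\to0$ as $|j|\to\infty$.

\begin{lem}\label{l:moments}
There are polynomials $P,P'$ of degree at most $D$, whose coefficient of $n^D$ is $\nu_G=\EE[e(0,0)]$, such that $\EE[Y_0]=P(n)+o(1)$ and $\EE[Y']=P'(n)+o(1)$. Moreover, uniformly for $|j|\leq2R$,
\[
\Cov(Y_0,Y_j)=\gamma_jn^D+O(n^{D-1}R^{C_d}),\qquad\Var Y'=\sigma^2n^D+O(n^{D-1}R^{C_d}).
\]
\end{lem}
\begin{proof}
For fixed $R$, the mean of $e_R(x,0)$ depends on $x$ and $n$ only through the distances from $x$ to the faces of $\Lambda_n$, truncated at $R+1$. So $\EE[Y_0]$ is a polynomial $P_R(n)$ of degree at most $D$ for $n\geq2R+3$. Its coefficient of $n^D$ is the mean of $e_R$ in the whole lattice.

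By \eqref{e:stab}, $|P_R(n)-P_{R'}(n)|\leq Cn^De^{-cR^{1/4}}$ for $R\leq R'\leq2R$ and $n\geq5R$. Interpolating at $n=5R,\dots,5R+D$, we see that the coefficients of $P_R$ converge as $R\to\infty$, with error at most $Ce^{-cR^{1/4}}$. This defines $P$, and $P'$ is obtained in the same way. Their coefficient of $n^D$ is $\EE[e(0,0)]$. It equals $\nu_G$ by Proposition~\ref{p:sandwich} and Theorem~\ref{t:old}.

In the covariances, only pairs of columns within distance $4R$ contribute. The pairs within distance $6R$ of $\partial\Lambda_n$ contribute $O(n^{D-1}R^{C_d})$. For the others we replace $e_R$ by $e$ and use \eqref{e:decay}, at a total cost $o(1)$.
\end{proof}

Since $0\leq\tau\leq n^D$, Proposition~\ref{p:sandwich} also gives
\begin{equation}\label{e:tauY}
\|\tau(n,h)-Y'\|_2\to0.
\end{equation}

\begin{lem}\label{l:sigma}
We have $\nu_G>0$, $\sigma>0$ and $\sup_{j\neq0}|\gamma_j|<\sigma^2$.
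\end{lem}
\begin{proof}
Let $a$ be the minimum of the support of $G$. We first show that $\nu_G>a$. If $a=0$, this follows from Theorem~\ref{t:old}, since $G(\{0\})\leq1-\mu<1-p_c(d)$. If $a>0$ and $\nu_G=a$, then a.s.\ $S_0^\infty$ has a single edge in each column, of capacity $a$. It is then a horizontal layer all of whose capacities equal $a$. This has probability zero, as $G$ is not a Dirac mass.

Put $\delta=(\nu_G-a)/4$. Let $B\subset\Lambda_n$ be a cube with $L$ vertices per side, at distance more than $2R$ from $\partial\Lambda_n$, and let $V_B=\{[x,0]:x\in B\}$. Fix $L$ large. By \eqref{e:stab}, \eqref{e:decay} and the proof of Proposition~\ref{p:sandwich}, the following hold with probability at least $1/2$, for all large $n$:
\begin{itemize}
\item a minimal cutset $\partial A$ for $\tau$ agrees with $S_0^\infty$ in the columns of $B$ and in their neighbours;
\item its edges in these columns have heights in $[-\sqrt L,\sqrt L]$;
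\item $\sum_{x\in B}e(x,0)\geq(\nu_G-\delta)L^D$.
\end{itemize}
Let $\tilde t\leq t$ agree with $t$ outside $V_B$ and have the law of $t$ conditioned on the event $\mathcal A_B$ that $t\leq a+\delta$ on $V_B$. Always $\tau(\tilde t)\leq\tau(t)$. On the event above, replace $A$ in the columns of $B$ by the vertices of height at most $0$. For large $L$ this gives
\[
\tau(\tilde t)\leq\tau(t)-(\nu_G-\delta)L^D+(a+\delta)L^D+CL^{D-1/2}\leq\tau(t)-2.
\]
Hence $\EE[\tau\mid\mathcal A_B]\leq\EE[\tau]-1$, and so $\Var\EE[\tau\mid t|_{V_B}]\geq\PP[\mathcal A_B]$. This last quantity is positive and independent of $n$. As in \cite{WA}, the centered conditional expectations for disjoint cubes are orthogonal projections of $\tau$ onto mutually orthogonal subspaces. So $\Var\tau\geq cn^D$, and $\sigma>0$ by \eqref{e:tauY} and Lemma~\ref{l:moments}.

Finally, $(\gamma_{i-j})$ is a limit of covariance matrices. If $|\gamma_j|=\gamma_0$ for some $j\neq0$, the equality case of Cauchy--Schwarz gives $|\gamma_{qj}|=\gamma_0$ for all $q$. This is impossible, and the supremum is less than $\gamma_0$ because $\gamma_j\to0$.
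\end{proof}

\section{Proof of the limit laws}\label{s:limit}

Consider the variables $Y'$, $Y_0$ and $Y_0+Y_j$ for $0<|j|\leq2R$. Each is a sum of at most $2n^D$ terms bounded by $CR$, with a dependency graph of degree at most $CR^D$. By Lemmas~\ref{l:moments} and~\ref{l:sigma}, each has variance at least $cn^D$. After centering and normalizing, (T2) bounds the $r$-th cumulant, for $r\geq3$ and large $n$, by
\begin{equation}\label{e:cum}
r!\,(CR^{C_d})^r\,n^{-D(r-2)/2}\leq r!/n^{r-2}.
\end{equation}
Here we used $D\geq3$ and $r\leq3(r-2)$.

\subsection{Proof of Theorem \ref{t:clt}}

By \eqref{e:cum}, the normalized variable $Y'$ converges in law to $\mathcal N(0,1)$. The theorem follows from Lemma~\ref{l:moments} and \eqref{e:tauY}.\qed

\subsection{Proof of Theorem \ref{t:gumbel}}

Let $X_k=(\EE[Y_0]-Y_k)/\sqrt{\Var Y_0}$. Let $I$ be either of the two sets of heights in Proposition~\ref{p:sandwich}, so that $|I|\sim h$. Put
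\[
V_I=a_h\Big(\max_{k\in I}X_k-b_h\Big).
\]
We show that $V_I$ converges in law to the Gumbel distribution and has bounded third absolute moment.

\emph{One and two heights.} By \eqref{e:cum} and (T3), $p(x):=\PP[X_0>x]\sim1-\Phi(x)$ uniformly on $[0,n^{1/4}]$. Let $\rho_j$ be the correlation of $X_0$ and $X_j$. By Lemmas~\ref{l:moments} and~\ref{l:sigma}, for large $n$, we have $|\rho_j|\leq1-c$ for $0<|j|\leq2R$, and $|\rho_j|\leq1/5$ for all but a bounded number of these $j$. Applying (T3) to $X_0+X_j$, for $1\leq x\leq2b_h$,
\[
\PP[X_0>x,\,X_j>x]\leq\PP[X_0+X_j>2x]\leq2e^{-x^2/(1+\rho_j)}.
\]
Since $p(x)\geq ce^{-x^2/2}/x$, it follows that
\begin{equation}\label{e:Xi}
\Xi(x):=\sum_{0<|j|\leq2R}\PP[X_j>x\mid X_0>x]\leq Cxe^{-cx^2}+CRxe^{-x^2/3}.
\end{equation}

\emph{Convergence in law.} Fix $y$ and let $x=b_h+y/a_h$. Then $|I|p(x)\to e^{-y}$ and $x^2\sim2\log h$. Since $R\leq Ch^{1/2}$, \eqref{e:Xi} gives $\Xi(x)\to0$. The error in (T4) is at most $h(4R+1)p(x)^2+hp(x)\Xi(x)$, which tends to $0$. Thus $\PP[V_I\leq y]\to\exp(-e^{-y})$.

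\emph{Upper tail.} For $y\geq0$ with $b_h+y/a_h\leq n^{1/4}$, a union bound gives $\PP[V_I>y]\leq Ce^{-y/2}$. Larger values of $V_I$ have total probability at most $2he^{-\sqrt n/2}$, and $|V_I|$ is at most a power of $n$.

\emph{Lower tail.} Let $x=b_h-y/a_h\in[1,b_h]$ and $\lambda=|I|p(x)$. Then
\[
\lambda\geq ce^{(b_h^2-x^2)/2}\geq ce^{y/3}\qquad\text{and}\qquad e^{-x^2/3}\leq C(\lambda x/h)^{2/3}.
\]
By \eqref{e:Xi} and $R\leq Ch^{1/2}$, we get $\Xi(x)\leq C(1+\lambda^{2/3})$. The number of $k\in I$ with $X_k>x$ has mean $\lambda$ and variance at most $\lambda(1+\Xi(x))$. Chebyshev's inequality gives
\[
\PP[V_I\leq-y]\leq C\lambda^{-1/3}\leq Ce^{-y/9}.
\]
In particular, the event $\{\max_IX_k\leq1\}$ has probability at most $h^{-1/5}$ for large $n$. On this event, $|V_I|\leq a_h(b_h+|X_k|)$ for any fixed $k\in I$. The sixth moment of $X_k$ is bounded by \eqref{e:cum}. By Cauchy--Schwarz, this event contributes $o(1)$ to $\EE|V_I|^3$. Altogether $\EE|V_I|^3\leq C$.

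\emph{Conclusion.} By Proposition~\ref{p:sandwich}, outside a negligible event, the variable
\[
a_h\Big(\frac{\EE[Y_0]-\phi(n,h)}{\sqrt{\Var Y_0}}-b_h\Big)
\]
lies between the two variables $V_I$. It is always bounded by a power of $n$. It therefore converges to the Gumbel law, together with its first two moments.

By Lemma~\ref{l:moments}, $\EE[Y_0]=P(n)+o(1)$ and $\sqrt{\Var Y_0}=\sigma n^{D/2}(1+O(n^{-9/10}))$. Since $a_hb_h\leq2n^\kappa$, we may replace these two quantities by $P(n)$ and $\sigma n^{D/2}$. The Gumbel law has variance $\pi^2/6$, so
\[
\Var\phi(n,h)\sim\frac{\sigma^2n^D}{a_h^2}\cdot\frac{\pi^2}6=\frac{\pi^2\sigma^2}{12}\,\frac{n^{d-1}}{\log h}.
\]
This completes the proof.\qed

\end{document}
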